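\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{Busemann $G$-space general position}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Codimension 1 transversality and homology manifold bordism are applied to
the problem of recognizing Busemann $G$-spaces as manifolds.

First, we solve the general position problem: every $G$-space of finite
dimension $n\geq 5$ has the disjoint disks property.

Second, we deduce that such a space is a topological manifold if and only
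if its resolution obstruction is zero.

Third, we show that the obstruction is zero if the space has a normed
tangent space at a single point. This proves the Busemann conjecture for
every $n$-dimensional $G$-space with a non-empty open subset of finite
$n$-dimensional Hausdorff measure. The conjecture in general remains open.
\end{abstract}

\maketitle

\section*{Contents}
\begin{itemize}
\item[~] Introduction
\item[1.] $G$-spaces and homology manifolds
\item[2.] Codimension 1 transversality in small spheres
\item[3.] The disjoint disks property
\item[4.] Bordism to the tangent space
\item[5.] $G$-spaces of finite Hausdorff measure
\item[~] References
\end{itemize}

\section*{Introduction}

A $G$-space is a metric space whose geodesics extend in the same way as
those of a Finsler manifold. It is not assumed to have coordinates, and the
basic question is whether it must have them.

\medskip

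\noindent{\bf Definition} (Busemann \cite{Bu})
A {\it $G$-space} is a metric space $(X,d)$ with the following properties.
Say that $z$ {\it extends} a pair $(x,y)$ of distinct points if $z\neq y$
and $d(x,y)+d(y,z)=d(x,z)$.
\begin{itemize}
\item[(i)] Closed bounded subsets are compact.
\item[(ii)] If $x\neq z$ then $z$ extends some pair $(x,y)$.
\item[(iii)] Each point has a neighborhood in which every pair of distinct
points is extended by some point of $X$.
\item[(iv)] If $z_1,z_2$ extend $(x,y)$ and $d(y,z_1)=d(y,z_2)$ then
$z_1=z_2$.
\end{itemize}

\medskip

The {\it Busemann conjecture} of 1955 asserts that $G$-spaces are
topological manifolds. It was proved in dimensions $\leq 2$ by Busemann
\cite{Bu}, in dimension 3 by Krakus \cite{Kr}, and in dimension 4 by
P.~Thurston \cite{Th}. In higher dimensions it is known under additional
geometric hypotheses. These include an Alexandrov curvature bound
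(Berestovskii \cite{Be}), non-positive curvature in the sense of Busemann
(Andreev \cite{An}), and the convexity and concavity conditions in the
recent work of Fujioka and Gu (see \cite{FG}).

\medskip

A finite-dimensional $G$-space is a homology manifold (\cite{Th}), so the
recognition theorem of Edwards and Quinn applies to it.

\medskip

\noindent{\bf Definition}
(i) An {\it $n$-dimensional homology manifold} is a Euclidean neighborhood
retract ($ENR$) whose local homology groups at each point are those of
$\R^n$.\\
(ii) A metric space has the {\it disjoint disks property} if any two maps
from $D^2$ to the space can be uniformly approximated by maps with disjoint
images.

\medskip

\noindent{\bf Theorem} (Manifold recognition, Edwards \cite{Ed}, Quinn
\cite{Qu})\\
{\it A connected homology manifold $X$ of dimension $n\geq 5$ is a
topological manifold if and only if it has the disjoint disks property and
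its resolution obstruction $i(X)\in\Z$ is zero.}

\medskip

The Busemann conjecture in a dimension $n\geq 5$ thus splits into a general
position problem and a resolution problem. As far as we know, neither has
been solved in any such dimension; see the survey of Halverson and
Repov\v{s} \cite{HR}. A $G$-space $X$ is locally the product of a small
sphere with a line, so the results of Daverman \cite{Da} give the disjoint
disks property for $X\times\R$. They do not give it for $X$.

\medskip

Our first main result solves the general position problem.

\begin{theorem}\label{ddp}
Every $G$-space of finite dimension $n\geq 5$ has the disjoint disks
property.
\end{theorem}

Our second main result follows: the conjecture in these dimensions is
equivalent to the vanishing of one integer.

\begin{theorem}\label{recog}
The following conditions on a $G$-space $X$ of finite dimension $n\geq 5$
are equivalent\,:
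\begin{itemize}
\item[(i)] $X$ is a topological manifold,
\item[(ii)] $X\times\R^k$ is a topological manifold for some $k\geq 0$,
\item[(iii)] $i(X)=0$.
\end{itemize}
\end{theorem}

Our third main result gives cases of the conjecture which involve no
curvature or convexity hypothesis. Normed tangent spaces are defined in
Chapter 4, and $\HH^n$ denotes $n$-dimensional Hausdorff measure.

\begin{theorem}\label{cases}
A $G$-space $X$ of finite topological dimension $n$ is a topological
manifold in each of the following cases\,:
\begin{itemize}
\item[(i)] $X$ has a normed tangent space at some point,
\item[(ii)] $\HH^n(O)<\infty$ for some non-empty open subset $O\subset X$.
\end{itemize}
\end{theorem}

We do not prove that $i(X)=0$ for all $G$-spaces, nor that all $G$-spaces
are finite-dimensional. These two questions are what remains of the
conjecture.

\medskip

The theme of transversality is taken from Johnston and Ranicki \cite{JR}. They test
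whether a homology manifold behaves like a manifold by cutting it along
transverse submanifolds, and they compute the resolution obstruction by
carrying it across bordisms to a space where it is known. Our arguments
resemble both steps.

In Chapter 2 we cut a small sphere of a $G$-space along hypersurfaces which
can be pushed off themselves to either side. The pushes are made by moving
out along the rays from one point and back along the rays from another.
They take the place of a normal line bundle, and the hypersurfaces need not
be $ENR$s. In Chapter 3 we show that a disk can be moved off any arc in
such a hypersurface, and that unions of these arcs approximate all paths.
In Chapter 4 we construct a homology manifold bordism from a ball in $X$ to
a tangent space. No surgery theorem of \cite{JR} is used. In particular,
nothing depends on the $TOP$ reduction of the Spivak fibration, which is
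called into question in \cite{HLWW}.

\medskip

Several other ingredients have precedents. Thurston \cite{Th} also works
through the small spheres. Disks are pushed off a possibly non-$ENR$
hypersurface by Ancel and Guilbault \cite{AG}. The passage from arc--disk
general position in $S$ to disk--disk general position in $S\times\R$ is
due to Daverman \cite{Da}. Resolvability was applied to Gromov--Hausdorff
limits by Grove, Petersen and Wu \cite{GPW}. The measure theory in Chapter
5 follows the use of Bate's theorem for metric manifolds by Basso, Marti
and Wenger \cite{BMW}.

\section{$G$-spaces and homology manifolds}

We collect the standard facts which will be needed. Let $X$ be a $G$-space.
Open and closed balls are written $B(p,r)$ and $\overline{B}(p,r)$, and
spheres $S(p,r)$.

\medskip

A {\it segment} is an isometric embedding of a compact interval. Any two
points of $X$ are joined by a segment. By Chapter I of \cite{Bu}, each
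point has an open neighborhood $U$ for which there is a number
$L\geq 10\diam U$ with the following properties. For distinct $x,z\in U$
there is a unique segment
$$\gamma_{xz}~:~[0,L]\to X~~,~~\gamma_{xz}(0)=x~~,~~\gamma_{xz}(d(x,z))=z~.$$
Every shorter segment which starts at $x$ and passes through $z$ is a
restriction of $\gamma_{xz}$, and $\gamma_{xz}(t)$ is continuous in
$(x,z,t)$. We call $U$ a {\it normal neighborhood}, and $\gamma_{xz}$ the
{\it ray} from $x$ through $z$. Any two maps into $U$ are homotopic in $X$
along the segments joining their values.

\begin{lemma}\label{fill}
Let $K$ be a locally finite simplicial complex of dimension $\leq n$, and
let $\lambda$ map its vertices to $X$. Suppose that the vertices of each
simplex $\tau$ are sent to a set of diameter $\leq\delta_\tau$ whose closed
$n\delta_\tau$-neighborhood lies in the normal neighborhood $U$. Then
$\lambda$ extends to a map $K\to X$ such that each $\lambda(\tau)$ lies
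within $n\delta_\tau$ of the image of one vertex of $\tau$.
\end{lemma}

\begin{proof}
Order the vertices. On a simplex with vertices $w_0<\dots<w_j$ define
$\lambda$ by joining $\lambda(w_j)$ along segments to the image of the
opposite face. By induction on $j$ the image lies within $j\delta_\tau$ of
$\lambda(w_j)$.
\end{proof}

\begin{theorem}\label{thurston}{\rm (Thurston \cite{Th}, see also
\cite{HR})}\\
A $G$-space of finite dimension $n$ is a connected $n$-dimensional homology
manifold. If $n\leq 4$ it is a topological manifold.
\end{theorem}

A sphere $S=S(p,r)$ is {\it small} if $\overline{B}(p,5r)$ lies in a normal
neighborhood. In this case
\begin{equation}\label{product}
S\times(0,2r)\to B(p,2r)\backslash\{p\}~;~(x,t)\mapsto\gamma_{px}(t)
\end{equation}
is a homeomorphism, and $\overline{B}(p,r)$ is the cone on $S$. If $X$ has
finite dimension $n\geq 1$, it follows that $S$ is a compact
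$(n-1)$-dimensional homology manifold with the homology of $S^{n-1}$. Each
point of $X$ lies on a small sphere, centered at any nearby point. Thus $X$
is covered by open sets homeomorphic to products $S\times\R$.

\medskip

Let $W$ be an $m$-dimensional homology manifold with $m\geq 4$, and let
$A\subset W$ be closed with $\dim A\leq 1$. Alexander duality (\cite{Br},
Chapter V) gives
\begin{equation}\label{duality}
H_j(W,W\backslash A;\Z_2)~\cong~H^{m-j}_c(A;\Z_2)~=~0~~~(j\leq 2)~.
\end{equation}

We use the recognition theorem in the following form.

\begin{theorem}\label{quinn}
{\rm (i) (Quinn \cite{Qu})} A connected homology manifold $Y$ of dimension
$\geq 5$ has an invariant $i(Y)\in\Z$ such that $i(Y')=i(Y)$ for every
non-empty connected open $Y'\subset Y$, and $i(Y\times\R)=i(Y)$. It is zero
if and only if $Y$ is the image of a topological manifold under a proper
cell-like map.\\
{\rm (ii) (Edwards \cite{Ed}; see \cite{DH} for dimension 5)} If such an
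image $Y$ has the disjoint disks property then it is a topological
manifold.
\end{theorem}

\section{Codimension 1 transversality in small spheres}

\begin{definition}
A {\it polar structure} on a compact space $S$ at a point $y$ consists of a
map $h:S\to[0,1]$ and a continuous family of maps $g_t:S\to S$
($-1\leq t\leq 1$) with $g_0$ the identity, such that\,:
\begin{itemize}
\item[(i)] $h^{-1}(0)=\{y\}$, and $h^{-1}(1)$ is a single point $y^*$,
\item[(ii)] $t\,\big(h(g_t(x))-h(x)\big)\geq 0$, with strict inequality if
$t\neq 0$ and $x\neq y,y^*$.
\end{itemize}
The sets $h^{-1}(c)$ with $0<c<1$ are the {\it levels} of the structure.
\end{definition}

\begin{theorem}\label{polar}
A small sphere $S=S(p,r)$ in a $G$-space has a polar structure at each of
its points.
\end{theorem}

\begin{proof}
Let $q\in S$, so that $d(p,q)=r$. Define functions
$$u(x)~=~d(p,x)-d(q,x)\in[-r,r]~~,~~v(x)~=~d(p,x)+d(q,x)\geq r~,$$
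and let $\Sigma_s=v^{-1}(s)$ for $2r\leq s\leq 4r$.

Let $\gamma$ be a ray from $p$, and let
$$x=\gamma(t)~~,~~x'=\gamma(t')~~,~~0\leq t<t'\leq 4r~.$$
The triangle inequality gives $|d(q,x')-d(q,x)|\leq t'-t$. Hence
$$v(x')\geq v(x)~~,~~u(x')\geq u(x)~.$$
We determine the cases of equality.

If $v(x')=v(x)$ then $x'$ lies on a segment from $x$ to $q$. So $q$ lies on
the ray $\gamma_{xx'}$, which continues $\gamma$. Thus
$r=d(p,x)+d(x,q)=v(x)$.

If $u(x')=u(x)$ then $x$ lies on a segment from $x'$ to $q$, as well as on
a segment from $x'$ to $p$. So $p$ and $q$ both lie on the ray
$\gamma_{x'x}$, at or beyond $x$. Thus $|u(x)|=|u(x')|=r$.

The same arguments apply to the rays from $q$, with $u$ replaced by $-u$.

\medskip

It follows that each ray from $p$ meets each $\Sigma_s$ in exactly one
point. The continuous bijection of compact spaces
$$v^{-1}[2r,4r]\to S\times[2r,4r]~;~x\mapsto(\gamma_{px}(r),v(x))$$
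is therefore a homeomorphism. Sliding along the rays from $p$ thus defines
homeomorphisms
$$P_{s,s'}~:~\Sigma_s\to\Sigma_{s'}$$
which depend continuously on $s,s'$. The rays from $q$ similarly define
$Q_{s,s'}:\Sigma_s\to\Sigma_{s'}$. Set
$$h~=~\frac{r-u}{2r}~:~\Sigma_{3r}\to[0,1]~~,~~
g_t~=~Q_{3r-rt,3r}\,P_{3r,3r-rt}~:~\Sigma_{3r}\to\Sigma_{3r}~.$$

For $t>0$ the map $g_t$ moves a point $x$ inwards along a ray from $p$, and
then outwards along a ray from $q$. Neither step increases $u$, and the
first strictly decreases $u$ unless $|u(x)|=r$. For $t<0$ both inequalities
are reversed. This verifies (ii).

The only point of $\Sigma_{3r}$ with $u=r$ is $\gamma_{pq}(2r)$, and the
only point with $u=-r$ is $\gamma_{qp}(2r)$. So $(h,g_t)$ is a polar
structure on $\Sigma_{3r}$ at $\gamma_{pq}(2r)$. Radial projection from $p$
carries it to a polar structure on $S$ at $q$.
\end{proof}

For the rest of this Chapter let $S$ be a compact connected $m$-dimensional
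homology manifold, with $m\geq 4$ and $H_1(S;\Z_2)=0$. Fix a polar
structure on $S$ and a number $0<c<1$, and write
$$S_-~=~\{h<c\}~~,~~E~=~\{h=c\}~~,~~S_+~=~\{h>c\}~.$$
The next two results show that $E$ is a two-sided hypersurface in the sense
which is needed for general position.

\begin{lemma}\label{sides}
{\rm (i)} The sets $S_\pm$ are path connected, and each point of $E$ is the
end of a path which otherwise lies in $S_\pm$.\\
{\rm (ii)} For each $\epsilon>0$ there is $\delta>0$ with the following
property. For $j=1,2$, every map $\partial D^j\to S_\pm\cup E$ with image
of diameter $<\delta$ extends to a map $D^j\to S_\pm\cup E$ which has image
of diameter $<\epsilon$ and sends the interior of $D^j$ into $S_\pm$.
\end{lemma}

\begin{proof}
We treat $S_+$. For $S_-$ replace $h$ by $1-h$ and $t$ by $-t$.

(i) If $h(x)\geq c$ then the path $g_t(x)$ lies in $S_+$ for $0<t\leq 1$.
The sequence $h(g_1^k(x))$ is non-decreasing, so any accumulation point $z$
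of the iterates $g_1^k(x)$ has $h(g_1(z))=h(z)\geq c$. Thus $z=y^*$. By
concatenating these paths we join $x$ to points arbitrarily near $y^*$.
Such points can be joined to $y^*$ in $S_+$, since $S$ is locally path
connected.

(ii) Choose $t_0>0$ such that $g_t$ moves each point by less than
$\epsilon/4$ for $0\leq t\leq t_0$. The open set $N=g_{t_0}^{-1}(S_+)$
contains the compact set $S_+\cup E$. As $S$ is a compact $ENR$, there is
$\delta>0$ such that every $f:\partial D^j\to S_+\cup E$ with image of
diameter $<\delta$ extends to a map $F:D^j\to N$ with image of diameter
$<\epsilon/4$. Use $g_tf$ ($0\leq t\leq t_0$) on a collar of
$\partial D^j$, and $g_{t_0}F$ on the remaining disk.
\end{proof}

\begin{prop}\label{level}
{\rm (i)} Let $A\subset E$ be compact with $\dim A\leq 1$, possibly empty.
Then $E\backslash A$ is dense in $E$. For each $\epsilon>0$ there is
$\delta>0$ such that any two points of $E\backslash A$ at distance
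$<\delta$ are joined by a path in $E\backslash A$ of diameter
$<\epsilon$.\\
{\rm (ii)} $E$ is non-empty and arcwise connected.
\end{prop}

\begin{proof}
We begin with the following observation.

\smallskip

\noindent{\bf Claim:} {\it Let $x,x'\in E$ be joined by a path in
$S_+\cup E$ and by a path in $S_-\cup E$. If the resulting loop is
null-homologous mod $2$ in a compact set $C\subset S$, then $x$ and $x'$
lie in the same component of $C\cap E$.}

\smallskip

Suppose not. Then $C\cap E$ is a disjoint union of closed sets $C_0\ni x$
and $C_1\ni x'$. Choose a map $\theta:C\to[0,1]$ which is $0$ on $C_0$ and
$1$ on $C_1$. Define a map $C\to S^1$ by $e^{i\pi\theta}$ where $h\geq c$,
and by $e^{-i\pi\theta}$ where $h\leq c$. The two formulae agree on
$C\cap E$. This map has degree $\pm 1$ on the loop, a contradiction.

\medskip

(i) Let $W$ be a connected open neighborhood in $S$ of a point of $E$. By
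\eqref{duality} the set $W\backslash A$ is connected. It meets both $S_+$
and $S_-$ by \ref{sides} (i), so it meets $E$. This proves density.

Let $W$ now be the open $\epsilon/2$-neighborhood in $S$ of a point
$x\in E\backslash A$, and let $x'\in E\backslash A$ be within $\delta$ of
$x$. By \ref{sides} (ii) the two points are joined by a short path with
interior in $S_+$, and by a short path with interior in $S_-$. The
resulting loop misses $A$. It is null-homotopic in $W$ if $\delta$ is small
enough, independently of $x$. By \eqref{duality} the map
$$H_1(W\backslash A;\Z_2)\to H_1(W;\Z_2)$$
is injective, so the loop is null-homologous in a compact subset of
$W\backslash A$. By the Claim, $x$ and $x'$ lie in a connected subset of
$(E\backslash A)\cap W$.

This holds for every $\epsilon$ and $x$, so the locally compact metric
space $E\backslash A$ is locally connected. Its connected open subsets are
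therefore arcwise connected. In particular $x$ and $x'$ are joined by a
path in $(E\backslash A)\cap W$.

(ii) The set $E$ is non-empty because $S$ is connected. By \ref{sides} (i)
the Claim applies to any two points of $E$, with $C=S$, since
$H_1(S;\Z_2)=0$. So $E$ is connected. It is compact, and locally connected
by (i) with $A=\emptyset$, so it is arcwise connected.
\end{proof}

\section{The disjoint disks property}

In this Chapter $S$ is a small sphere in a $G$-space of finite dimension
$n\geq 5$. It satisfies the hypotheses of Chapter 2 with $m=n-1$. By a
{\it level} we now mean a level of any polar structure on $S$.

\begin{lemma}\label{avoid}
Let $A$ be a compact subset of a level $E\subset S$, with $\dim A\leq 1$.
Every map $f:D^2\to S$ can be approximated by maps which miss $A$.
\end{lemma}

\begin{proof}
Triangulate $D^2$ finely. Let $K$ be the subcomplex consisting of the
triangles whose images meet $E$, together with their faces. Each simplex
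not in $K$ is mapped by $f$ into $S_+$ or $S_-$, and we give it the
corresponding sign. Give the sign $+$ to the triangles of $K$. Define a new
map $f'$ in three steps.

\smallskip

\noindent{\bf Step I:} Send each vertex of $K$ to a point of
$E\backslash A$ near its image under $f$, using the density in \ref{level}
(i). Set $f'=f$ on the other vertices.

\smallskip

\noindent{\bf Step II:} Send each edge of $K$ to a short path in
$E\backslash A$, using \ref{level} (i). An edge not in $K$, of sign $\pm$,
has its ends in $S_\pm\cup(E\backslash A)$. Send it to a short path with
interior in $S_\pm$, using \ref{sides} (ii).

\smallskip

\noindent{\bf Step III:} The boundary of a triangle of sign $\pm$ is now
mapped to a small loop in $S_\pm\cup(E\backslash A)$. Extend $f'$ over the
triangle by a small map which sends the interior into $S_\pm$, using
\ref{sides} (ii).

\smallskip

The map $f'$ misses $A$. The estimates in \ref{sides} and \ref{level} are
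uniform, so $f'$ is as close to $f$ as we please if the triangulation is
fine enough and the points in Step I are chosen near enough.
\end{proof}

\begin{lemma}\label{graph}
Every map $\alpha:\Gamma\to S$ from a finite graph can be approximated by
maps whose image lies in a finite union of arcs and points, each contained
in a level.
\end{lemma}

\begin{proof}
Let $0<\epsilon<\frac{1}{2}\diam S$. By Theorem \ref{polar} each point of
$S$ has a neighborhood $\{h<c\}$ of diameter $<\epsilon$, for some polar
structure at that point. Choose a finite cover of $S$ by such sets
$U_1,\dots,U_N$, none of which contains another. Let $E_i$ be the level
which bounds $U_i$, and let $V_i=S\backslash(U_i\cup E_i)$. By \ref{sides}
and \ref{level} the sets $U_i$, $E_i$ and $V_i\cup E_i$ are connected, and
$E_i\subset\overline{U}_i$.

\smallskip

\noindent{\bf Claim:} {\it If $U_i$ meets $U_j$ then $E_i$ meets $E_j$.}

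\smallskip

Suppose that $E_i\cap E_j=\emptyset$, so that $i\neq j$, and $E_i$ lies in
$V_j$ or in $U_j$. If $E_i\subset V_j$ then $U_j$ is a connected set which
meets $U_i$ and misses $E_i$, so $U_j\subset U_i$. If $E_i\subset U_j$ then
the connected set $S\backslash U_j$ misses $E_i$, so it lies in $U_i$ or in
$V_i$. It cannot lie in $U_i$, because
$\diam(U_i\cup U_j)<2\epsilon<\diam S$. So it lies in $V_i$, and
$U_i\subset U_j$. Both conclusions contradict the choice of the cover.

\smallskip

Subdivide $\Gamma$ so that each edge $e$ is mapped by $\alpha$ into some
$U_{i(e)}$. For each vertex $w$ choose a set $U_{i(w)}$ containing
$\alpha(w)$, and send $w$ to any point of $E_{i(w)}$. If $e$ has ends
$w,w'$ then $E_{i(e)}$ meets both $E_{i(w)}$ and $E_{i(w')}$, by the Claim.
By \ref{level} (ii) we may send $e$ to a concatenation of three arcs,
possibly degenerate, lying in $E_{i(w)}$, $E_{i(e)}$ and $E_{i(w')}$. The
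new map is within $2\epsilon$ of $\alpha$.
\end{proof}

\begin{prop}\label{arcdisk}
Any maps $\alpha:\Gamma\to S$ and $f:D^2\to S$, with $\Gamma$ a finite
graph, can be approximated by maps with disjoint images.
\end{prop}

\begin{proof}
Approximate $\alpha$ as in \ref{graph}. Move $f$ off the finitely many arcs
and points in turn, using \ref{avoid}. Make each move small enough to
preserve the disjointness already achieved.
\end{proof}

We shall use the controlled homotopy extension property of an $ENR$: a
sufficiently small perturbation of a map on a subcomplex of $D^2$ extends
to a small perturbation on all of $D^2$. The following deduction is
Daverman's \cite{Da}, and is included for completeness.

\begin{prop}\label{timesR}
The product $S\times\R$ has the disjoint disks property.
\end{prop}

\begin{proof}
Let $f_k=(a_k,b_k):D^2\to S\times\R$ be given, for $k=1,2$. Triangulate
$D^2$ so that each triangle has small image under both maps, and let
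$\Gamma$ be the 1-skeleton. Apply \ref{arcdisk} and homotopy extension
twice, the second time with a smaller perturbation, to arrange that
$$a_1(\Gamma)\cap a_2(D^2)~=~\emptyset~~,~~
a_2(\Gamma)\cap a_1(D^2)~=~\emptyset~.$$

Inside each triangle $\tau$ choose a smaller concentric triangle $\tau'$.
Let $\rho:D^2\to D^2$ be a map which fixes $\Gamma$, stretches each $\tau'$
over $\tau$, and sends the rest of $\tau$ to $\partial\tau$. Approximate
$b_k$ by a function $b'_k$ which is constant on each $\tau'$, choosing all
the constants for $k=1$ different from all those for $k=2$. The maps
$(a_k\rho,b'_k)$ approximate the $f_k$.

Suppose that $(a_1\rho,b'_1)(z_1)=(a_2\rho,b'_2)(z_2)$. The displayed
conditions show that neither $\rho(z_1)$ nor $\rho(z_2)$ is in $\Gamma$. So
both $z_1$ and $z_2$ lie in the smaller triangles, and
$b'_1(z_1)\neq b'_2(z_2)$. This is a contradiction.
\end{proof}

\noindent{\bf Proof of Theorem \ref{ddp}}:
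By \eqref{product} and \ref{timesR} the space $X$ is covered by open sets
with the disjoint disks property. Given $f_1,f_2:D^2\to X$, triangulate
$D^2$ so finely that, for any two triangles $\tau_1,\tau_2$, the images
$f_1(\tau_1)$ and $f_2(\tau_2)$ either are disjoint or lie in one of these
open sets. This condition is preserved by small perturbations. Separate the
images for one pair $(\tau_1,\tau_2)$ at a time, extending each
perturbation over $D^2$. Make each perturbation small enough to preserve
the earlier separations. \qed

\medskip

\noindent{\bf Proof of Theorem \ref{recog}}:
Condition (i) implies (ii). By \ref{quinn} (i), condition (ii) implies that
$i(X)=i(X\times\R^k)=0$. Condition (iii) implies (i) by Theorems \ref{ddp},
\ref{thurston} and \ref{quinn}. \qed

\section{Bordism to the tangent space}

\begin{definition}\label{tangent}
An $n$-dimensional $G$-space $X$ has a {\it normed tangent space} at a
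point $p$ if there are an $n$-dimensional normed vector space $V$ and a
continuous map $\phi$ from a neighborhood of $p$ to $V$, with $\phi(p)=0$,
such that as $r\to 0$\,:
\begin{itemize}
\item[(a)] $\big|\,\|\phi(x)-\phi(y)\|-d(x,y)\,\big|=o(r)$, uniformly for
$x,y\in B(p,r)$,
\item[(b)] every $w\in V$ with $\|w\|\leq r$ is within $o(r)$ of
$\phi(B(p,2r))$, uniformly in $w$.
\end{itemize}
\end{definition}

The map $\phi$ need not be injective on any neighborhood of $p$.

\begin{theorem}\label{bordism}
If a $G$-space $X$ of finite dimension $n\geq 5$ has a normed tangent space
at a point $p$, then $i(X)=0$.
\end{theorem}

\begin{proof}
By (a) there is an open ball $U$ about $p$, contained in a normal
neighborhood, on which
\begin{equation}\label{compare}
\tfrac{1}{2}d(p,x)~\leq~\|\phi(x)\|~\leq~2d(p,x)~.
\end{equation}
We construct a bordism from $U$ to $V$, with an open collar attached along
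$V$.

\smallskip

\noindent{\bf Step I:} The space $W$.

\smallskip

As a set, let
$$W~=~\big(U\times(0,1)\big)\sqcup\big(V\times(-1,0]\big)~.$$
Define $\Phi:W\to V\times(-1,1)$ to be the identity on $V\times(-1,0]$, and
by
$$\Phi(x,t)~=~(\phi(x)/t,\,t)~~~(x\in U,~0<t<1)~.$$
Give $W$ the topology generated by the open subsets of $U\times(0,1)$ and
the inverse images under $\Phi$ of open sets. Both parts of $W$ keep their
usual topologies. A sequence $(x_k,t_k)$ with $t_k>0$ converges to $(w,0)$
if and only if $t_k\to 0$ and $\phi(x_k)/t_k\to w$. In that case
$d(p,x_k)=O(t_k)$, by \eqref{compare}.

The space $W$ is Hausdorff and second countable. By \eqref{compare} the
inverse image under $\Phi$ of a small compact neighborhood of $(w,0)$ is
compact. So $W$ is locally compact and metrizable. It is a countable union
of compact sets of dimension $\leq n+1$, so $\dim W\leq n+1$. It is
connected, since both parts are connected and $(p,t)\to(0,0)$ as $t\to 0$.

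\smallskip

\noindent{\bf Step II:} An approximate inverse of $\phi$.

\smallskip

Choose a locally finite triangulation of $V\backslash\{0\}$ in which the
simplices containing a point $w$ have diameter $o(\|w\|)$ as $w\to 0$. For
each vertex $w$ near $0$ use (b) to choose $\sigma(w)\in B(p,2\|w\|)$ with
$\|\phi\sigma(w)-w\|=o(\|w\|)$. By (a) the vertices of a simplex containing
$w$ are sent to a set of diameter $o(\|w\|)$. Extend $\sigma$ over the
simplices near $0$ by Lemma \ref{fill}, and set $\sigma(0)=p$. This gives a
continuous map from a neighborhood of $0$ in $V$ to $U$, with
$d(p,\sigma(w))=O(\|w\|)$. Applying (a) twice more gives
\begin{equation}\label{inverse}
\|\phi\sigma(w)-w\|~=~o(\|w\|)~~,~~d(\sigma\phi(x),x)~=~o(d(p,x))~.
\end{equation}

\noindent{\bf Step III:} $W$ is a homology manifold.

\smallskip

It suffices to consider a point $z=(w_0,0)$. Define a map $\Psi$ from a
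neighborhood of $z$ in $V\times(-1,1)$ to $W$, as the identity for
$t\leq 0$ and by
$$\Psi(w,t)~=~(\sigma(tw),\,t)~~~(t>0)~.$$
It is continuous at $t=0$ by \eqref{inverse}. For $t>0$ we have
$$\Phi\Psi(w,t)~=~(\phi\sigma(tw)/t,\,t)~~,~~
\Psi\Phi(x,t)~=~(\sigma\phi(x),\,t)~.$$

Near $z$, deform $\Phi\Psi$ to the identity along straight lines in $V$,
and deform $\Psi\Phi$ to the identity along segments in $X$. Both
homotopies preserve $t$ and are stationary for $t\leq 0$. The first is
continuous at $t=0$ by \eqref{inverse}. For the second, suppose that
$(x_k,t_k)\to(w,0)$, and let $x'_k$ lie on the segment from $x_k$ to
$\sigma\phi(x_k)$. Then $d(x_k,x'_k)=o(t_k)$ by \eqref{inverse}, and
$\|\phi(x_k)-\phi(x'_k)\|=o(t_k)$ by (a). So $(x'_k,t_k)\to(w,0)$, as
required.

Let $N$ be a neighborhood of $z$ in $W$. For a small enough convex
neighborhood $N'$ of $z$ in $V\times(-1,1)$, the inclusion
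$\Phi^{-1}(N')\to N$ is homotopic to $\Psi\Phi$, which factors through
$N'$. Thus $W$ is locally contractible. By Step I it is an $ENR$.

The maps $\Phi,\Psi$ and the two homotopies preserve the complement of $z$,
since they preserve $t$ and are the identity for $t\leq 0$. By excision
they induce inverse isomorphisms
$$H_*(W,W\backslash\{z\})~\cong~H_*(V\times\R,(V\times\R)\backslash\{z\})~.$$

\smallskip

So $W$ is a connected $(n+1)$-dimensional homology manifold. It contains
both $U\times(0,1)$ and the manifold $V\times(-1,0)$ as open subsets. By
\ref{quinn} (i)
$$i(X)~=~i(U\times(0,1))~=~i(W)~=~i(V\times(-1,0))~=~0~.$$
\end{proof}

\noindent{\bf Proof of Theorem \ref{cases} (i)}:
For $n\leq 4$ apply Theorem \ref{thurston}. For $n\geq 5$ combine Theorems
\ref{bordism} and \ref{recog}. \qed

\section{$G$-spaces of finite Hausdorff measure}

We now show that the hypothesis of \ref{cases} (ii) gives a normed tangent
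space. A metric space is {\it purely $n$-unrectifiable} if every Lipschitz
image in it of a subset of $\R^n$ is $\HH^n$-null. We use the following
results.

\begin{theorem}\label{measure}
{\rm (i) (Liokumovich, Lishak, Nabutovsky and Rotman \cite{LLNR})} There is
a constant $C_n$ with the following property. If $Z$ is a compact metric
space and $\delta>C_n\HH^n(Z)^{1/n}$, then $Z$ has a finite open cover by
sets of diameter $<\delta$, with no point in more than $n$ of them.\\
{\rm (ii) (Bate \cite{Ba})} Let $Z$ be a compact purely $n$-unrectifiable
metric space with $\HH^n(Z)<\infty$ and
$\liminf_{r\to 0}r^{-n}\HH^n(B(z,r))>0$ for almost all $z\in Z$. Then every
$1$-Lipschitz map $Z\to\R^n$ is a uniform limit of $1$-Lipschitz maps with
null image.\\
{\rm (iii) (Kirchheim \cite{Ki})} If a compact metric space $Z$ is not
purely $n$-unrectifiable then there is a bi-Lipschitz embedding $g:F\to Z$
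of a compact set $F\subset\R^n$ of positive measure. For almost every
$e\in F$ there is a norm $\|\cdot\|$ on $\R^n$ such that
$$d(g(w),g(w'))~=~\|w-w'\|+o(|w-e|+|w'-e|)~~~(w,w'\in F)~.$$
{\rm (iv) (Federer \cite{Fe}, 2.10.19)} If $A$ is a compact subset of a
metric space $O$ with $\HH^n(O)<\infty$, then
$\HH^n(B(a,r)\backslash A)=o(r^n)$ for $\HH^n$-almost all $a\in A$.
\end{theorem}

Part (i) is the bound on Urysohn width in terms of Hausdorff content,
written in terms of covers.

\begin{lemma}\label{mass}
Let $C$ be a compact subset of a normal neighborhood in a $G$-space $X$ of
finite dimension $n\geq 1$. There are $c,r_0>0$ such that
$$\HH^n(\overline{B}(x,r))~\geq~cr^n~~~(x\in C,~0<r<r_0)~.$$
\end{lemma}

\begin{proof}
Choose $r_0$ such that the closed $5r_0$-neighborhood of $C$ lies in the
normal neighborhood. Let $Z=\overline{B}(x,r)$, $S=S(x,r)$ and
$\delta=r/(2n+1)$. By \ref{measure} (i) it suffices to show that $Z$ has no
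finite open cover by sets of diameter $<\delta$ with multiplicity $\leq n$.

Suppose that there is such a cover. Its nerve $K$ has dimension $\leq n-1$.
Let $\kappa:Z\to K$ be given by a partition of unity. Send each vertex of
$K$ to a point of the corresponding set of the cover, and extend to
$\lambda:K\to X$ by Lemma \ref{fill}, with $\delta_\tau=2\delta$. Then
$$d(\lambda\kappa(z),z)~<~(2n+1)\delta~=~r~~~(z\in Z)~.$$
The homotopy along segments from the inclusion to $\lambda\kappa$ therefore
keeps $S$ away from $x$. It follows that the isomorphism
$$H_n(Z,S)\to H_n(X,X\backslash\{x\})~=~\Z$$
factors through $H_n(K,K\backslash\lambda^{-1}(x))$. This group is zero,
since $K$ has dimension $\leq n-1$ and $K\backslash\lambda^{-1}(x)$ is an
open subset. This is a contradiction.
\end{proof}

\noindent{\bf Proof of Theorem \ref{cases} (ii)}:
We may assume that $n\geq 5$, and that $O$ is a relatively compact subset
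of a normal neighborhood, so that Lemma \ref{mass} applies at all points of
$O$. Let $Z\subset O$ be a closed ball.

\smallskip

\noindent{\bf Step I:} $Z$ is not purely $n$-unrectifiable.

\smallskip

For $z\in Z$ and small $r$ the set $Z\cap B(z,r)$ contains a closed ball of
$X$ of radius $r/3$, centered on a segment from $z$ to the center of $Z$.
So $Z$ satisfies the density hypothesis of \ref{measure} (ii), by Lemma
\ref{mass}.

Since $\dim Z=n$, Alexandroff's theorem gives a map $f:Z\to D^n$ whose
restriction $f^{-1}(S^{n-1})\to S^{n-1}$ does not extend to a map
$Z\to S^{n-1}$. The image of any map $f':Z\to\R^n$ within $1/2$ of $f$
contains every point $w$ with $|w|<1/2$. For otherwise radial projection
from $w$, followed by homotopy extension, would give such an extension.

Choose a $\Lambda$-Lipschitz map $f_1$ within $1/4$ of $f$, for some
$\Lambda>0$. If $Z$ were purely $n$-unrectifiable then \ref{measure} (ii),
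applied to $f_1/\Lambda$, would give a map within $1/2$ of $f$ with null
image. This is impossible.

\smallskip

\noindent{\bf Step II:} The tangent space.

\smallskip

Let $g:F\to Z$ be as in \ref{measure} (iii), and let $A=g(F)$. Since $g$ is
bi-Lipschitz, we can choose a Lebesgue density point $e\in F$ at which the
expansion in \ref{measure} (iii) holds, and such that $p=g(e)$ satisfies
the conclusion of \ref{measure} (iv). Let $V=(\R^n,\|\cdot\|)$. Extend the
Lipschitz map
$$A\to V~;~a\mapsto g^{-1}(a)-e$$
to a Lipschitz map $\phi:X\to V$, one coordinate at a time.

Every point of $B(p,r)$ is within $o(r)$ of $A$. Indeed, if $0<\epsilon<1$
and $x\in B(p,r)$ is at distance $>\epsilon r$ from $A$, then
$$\overline{B}(x,\epsilon r)~\subset~B(p,2r)\backslash A~.$$
The left side has measure $\geq c\epsilon^nr^n$ and the right side has
measure $o(r^n)$, which is impossible for small $r$.

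Condition (a) of Definition \ref{tangent} holds for points of $A$, by the
expansion in \ref{measure} (iii). It follows for all points of $B(p,r)$,
because they are within $o(r)$ of $A$ and $\phi$ is Lipschitz.

For (b), let $\|w\|\leq r$. Since $e$ is a density point of $F$, there is
$w'\in F$ with $\|w'-e-w\|=o(r)$. Then $\phi(g(w'))=w'-e$, and
$d(p,g(w'))\leq r+o(r)<2r$ for small $r$.

\smallskip

Thus $X$ has a normed tangent space at $p$, and it is a topological
manifold by Theorem \ref{cases} (i). \qed

\begin{thebibliography}{99}

\bibitem{AG} F. D. Ancel and C. R. Guilbault,
{\it $\mathcal Z$-compactifications of open manifolds},
Topology 38 (1999), 1265--1280.

\bibitem{An} P. D. Andreev,
{\it Proof of the Busemann conjecture for $G$-spaces of nonpositive
curvature}, St. Petersburg Math. J. 26 (2015), 193--206.

\bibitem{BMW} G. Basso, D. Marti and S. Wenger,
{\it Geometric and analytic structures on metric spaces homeomorphic to a
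manifold}, arXiv preprint (2023).

\bibitem{Ba} D. Bate,
{\it Purely unrectifiable metric spaces and perturbations of Lipschitz
functions}, Acta Math. 224 (2020), 1--65.

\bibitem{Be} V. N. Berestovskii,
{\it Busemann spaces with upper-bounded Aleksandrov curvature},
Algebra i Analiz 14 (2002).

\bibitem{Br} G. E. Bredon, {\it Sheaf theory}, second edition, Springer
(1997).

\bibitem{Bu} H. Busemann, {\it The geometry of geodesics}, Academic Press
(1955).

\bibitem{Da} R. J. Daverman,
{\it Detecting the disjoint disks property},
Pacific J. Math. 93 (1981), 277--298.

\bibitem{DH} R. J. Daverman and D. M. Halverson,
{\it The cell-like approximation theorem in dimension 5},
Fund. Math. 197 (2007), 81--121.

\bibitem{Ed} R. D. Edwards,
{\it The topology of manifolds and cell-like maps},
Proceedings of the International Congress of Mathematicians (Helsinki,
1978), 111--127.

\bibitem{Fe} H. Federer, {\it Geometric measure theory}, Springer (1969).

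\bibitem{FG} T. Fujioka and S. Gu,
{\it Finsler structure of Busemann $G$-spaces}, arXiv preprint.

\bibitem{GPW} K. Grove, P. Petersen and J.-Y. Wu,
{\it Geometric finiteness theorems via controlled topology},
Invent. Math. 99 (1990), 205--213; erratum, 104 (1991), 221--222.

\bibitem{HR} D. M. Halverson and D. Repov\v{s},
{\it The Bing--Borsuk and the Busemann conjectures},
Math. Commun. 13 (2008), 163--184.

\bibitem{HLWW} F. Hebestreit, M. Land, M. Weiss and C. Winges,
{\it Homology manifolds and euclidean bundles}, arXiv:2406.14677.

\bibitem{JR} H. Johnston and A. Ranicki,
{\it Homology manifold bordism},
Trans. Amer. Math. Soc. 352 (2000), 5093--5137.

\bibitem{Ki} B. Kirchheim,
{\it Rectifiable metric spaces: local structure and regularity of the
Hausdorff measure}, Proc. Amer. Math. Soc. 121 (1994), 113--123.

\bibitem{Kr} B. Krakus,
{\it Any 3-dimensional $G$-space is a manifold},
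Bull. Acad. Polon. Sci. 16 (1968), 737--740.

\bibitem{LLNR} Y. Liokumovich, B. Lishak, A. Nabutovsky and R. Rotman,
{\it Filling metric spaces}, Duke Math. J. 171 (2022), 595--639.

\bibitem{Qu} F. Quinn,
{\it An obstruction to the resolution of homology manifolds},
Michigan Math. J. 34 (1987), 285--291.

\bibitem{Th} P. Thurston,
{\it 4-dimensional Busemann $G$-spaces are 4-manifolds},
Differential Geom. Appl. 6 (1996), 245--270.

\end{thebibliography}

\end{document}
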